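\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Mb}{\overline{M}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
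\newcommand{\hot}{\mathbin{\widehat\otimes}}

\title{Virtual residues and the B-model in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a B-model in all genera for every quasi-projective Calabi--Yau Landau--Ginzburg space $(X,W)$ whose critical locus is proper, of any dimension. Projective Calabi--Yau manifolds are included. The genus $g$, $n$-point correlator is a residue on $X^{2g-2+n}$ with values in the tautological Chow ring of $\Mb_{g,n}$. The correlators form a cohomological field theory which extends both the virtual residue of Chang and Li and the Saito--Givental theory of isolated singularities. We also prove a Gauss--Manin equation and a Landau--Ginzburg/Calabi--Yau correspondence in all genera.
\end{abstract}

\maketitle

\section{Introduction}

Physicists attach a B-twisted topological theory to a Calabi--Yau manifold $X$ with a holomorphic function $W$. When $W$ has isolated critical points, its genus zero correlators are Grothendieck residues \cite{Va}. The isolated case leaves out compact Calabi--Yau manifolds, where $W=0$, and the total space $K_{\PP^4}$ with $W=p\sum x_i^5$, whose critical locus is the quintic threefold. Chang and Li \cite{CL} introduced the virtual residue to obtain the genus zero correlators for such critical loci. They asked whether the higher genus theory of an arbitrary $(X,W)$ has an algebro-geometric model, perhaps given by a virtual residue on a space containing the moduli of curves. We construct such a model.

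Let $k$ be a field of characteristic zero. By an \emph{LG space} we mean a smooth quasi-projective $k$-variety $X$ of pure dimension $d\ge1$, a regular function $W$ with proper critical locus $Z$, and a nowhere vanishing $d$-form $\zeta$. Put
$$H=\HH^{*+d}\bigl(X,(\Omega^\bullet,dW\wedge)\bigr),\qquad
H_+=\HH^{*+d}\bigl(X,(\Omega^\bullet[[z]],zd+dW\wedge)\bigr).$$
Contraction with $\zeta$ identifies polyvector fields with forms. This makes $H$ a graded commutative algebra with unit $\zeta$. It has the pairing $\eta(a,b)=\Res_Z\frac{(a\cdot b)\zeta}{dW}$, which is perfect by Serre duality. By the Barannikov--Kontsevich theorem, $H_+$ is free over $k[[z]]$ and $H_+/z=H$. The pairing $\eta$ extends to a higher residue pairing $\langle\,,\rangle$ on $H_+$ (Lemma \ref{pairing}; compare \cite{LW,Sa}).

As usual, the higher genus theory depends on a \emph{splitting}: a degree preserving linear section $\sigma:H\to H_+$ with $\langle\sigma a,\sigma b\rangle=\eta(a,b)$. Splittings always exist. Write
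$$D_\sigma=(\sigma\otimes\sigma)\eta^{-1}\in H_+\hot H_+,$$
and call the two formal variables $z$ and $w$.

Let $\pi:\Mb_{g,n+1}\to\Mb_{g,n}$ be the forgetful map, and let $\xi_G:\Mb_G\to\Mb_{g,n}$ be the gluing map of a stable graph $G$. Given multilinear classes $\Omega_{g,n}$, we write $\Omega_G(a;P)$ for their product over the vertices of $G$, with $a=(a_1,\dots,a_n)$ inserted at the legs and the symmetric tensor $P$ at every edge.

\begin{theo}\label{main}
For every LG space and every splitting $\sigma$ there are canonical $S_n$-equivariant maps to the tautological Chow ring,
$$\Omega_{g,n}=\Omega^\sigma_{g,n}:H_+^{\otimes n}\longrightarrow R^*(\Mb_{g,n})\otimes k\qquad(2g-2+n>0),$$
taking multiplication by $z$ in the $i$-th factor to multiplication by $\psi_i$. They are the residues \eqref{definition} along $Z^{2g-2+n}\subset X^{2g-2+n}$, and have the following properties.
\begin{enumerate}
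\item If $G$ has one edge, then $\xi_G^*\Omega_{g,n}(a)=\Omega_G(a;D_\sigma)$. Thus the restriction to $\sigma(H)$ is a cohomological field theory on $(H,\eta)$.
\item $\Omega_{0,3}(a,b,c)=\Res_Z\frac{(a\cdot b\cdot c)\zeta}{dW}$, the inputs being reduced modulo $z$.
\item $\Omega_{g,n+1}(a,\zeta)=\pi^*\Omega_{g,n}(a)$. In particular the theory has a unit if $\zeta\in\sigma(H)$.
\item If $\sigma'$ is another splitting and $D_\sigma-D_{\sigma'}=(z+w)P$, then
$$\Omega^{\sigma'}_{g,n}(a)=\sum_G\frac1{|\Aut G|}\,\xi_{G*}\Omega^\sigma_G(a;P).$$
\item If $Z$ is finite, then $\Omega_{g,n}$ is the limit of Givental's graph sums \eqref{graphsum} along a Morse perturbation of $W$.
\item Let $\partial$ be a derivation of $k$, and let $\nabla$ be the corresponding Gauss--Manin connection. Suppose that $\sigma$ is flat, meaning that $z\nabla\sigma(b)=\sigma(Cb)+z\sigma(\nabla^\sigma b)$ for operators $C,\nabla^\sigma$ on $H$. Then for $a_i\in H\cong\sigma(H)$,
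$$\partial\,\Omega_{g,n}(a)-\sum_i\Omega_{g,n}(\dots,\nabla^\sigma a_i,\dots)=-\pi_*\Omega_{g,n+1}(a,z\nabla\zeta).$$
\end{enumerate}
\end{theo}

Taking for $k$ the function field of the base of a family, (6) says that differentiating along the family adds a marked point. Properties (4) and (6) are the cycle-valued forms of the Feynman rules and the covariant derivative rule of Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV}. For projective $X$ and $W=0$, the classes also have the codimension predicted by mirror symmetry (Corollary \ref{dimension}).

The second theorem treats the motivating example of \cite{CL}. Let $V$ be a bundle of rank $c$ on a smooth quasi-projective variety $Y$, with $\omega_Y\otimes\det V$ trivialized. Let $s$ be a transverse section whose zero locus $Q$ is projective of positive dimension. Let $X$ be the total space of $V^*$, and let $W$ be the pairing with $s$. The trivialization gives volume forms $\zeta_X$ and $\zeta_Q$.

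\begin{theo}\label{LGCY}
Let $\epsilon\in k$ satisfy $\epsilon^2=(-1)^c$. There is an isometry $H_+(Q,0)\cong H_+(X,W)$, sending $\zeta_Q$ to $\epsilon\zeta_X$, which identifies the classes $\Omega_{g,n}^\sigma$ of $(Q,0,\zeta_Q)$ and $(X,W,\epsilon\zeta_X)$ for all $g,n,\sigma$. In particular $(K_{\PP^4},p\sum x_i^5)$ and the Fermat quintic have the same B-model in every genus.
\end{theo}

The closest earlier work concerns isolated critical points. Givental \cite{Gi} defined the higher genus theory of a Morse function. Milanov \cite{Mi} proved that its ancestor potential extends over the unfolding of any isolated singularity. Janda \cite{Ja1} proved an extension theorem across the discriminant at the level of classes, using Pixton's relations. The reduction to an $A_2$ point in codimension one, which we also use, comes from these papers. It does not apply directly to a general LG space, which may have no Morse perturbation at all: on a projective variety every function is locally constant.

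For compact Calabi--Yau manifolds there are two other approaches. One is the quantization of BCOV theory by Costello and Li \cite{CoL}. The other is the theory of categorical enumerative invariants \cite{Co,CT}; see \cite{De} for its relation to $\Mb_{g,n}$, and \cite{ST,Tu} for the holomorphic anomaly equations. These rest on renormalization and on chains of Riemann surfaces, and they give neither algebraic cycles nor tautological classes. We do not prove that our invariants agree with theirs.

Our method is to perturb $W$ on affine open subsets only. On the space of such perturbations, the relevant complexes are concentrated in one degree and satisfy a Hartogs property. Givental's formula therefore defines maps of modules, which glue with no choice of homotopies. Their derived restriction to the unperturbed function gives the global theory. To make the formula local on $X$, we do not sum over the critical points. We record instead one point of $X$ for each pair of pants of the curve.

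\medskip
\noindent{\bf Convention.} Chow rings of moduli of curves have rational coefficients and serve only as coefficient spaces. We put $\kappa_j=\pi_*\psi_{n+1}^{j+1}$, so $\kappa_0=2g-2+n$. The Koszul sign rule is understood. For the freeness of $H_+$ over $\CC$, in the analytic topology, see \cite[Theorem 1.4]{Mo}. The algebraic statement over $k$ follows by GAGA and the Lefschetz principle, since the cohomology sheaves of $(\Omega^\bullet,dW\wedge)$ are coherent with proper support.

\section{Virtual residue and graph sums}

\subsection{The virtual residue}
Let $H_i(Z)=\HH_Z^{2d-i}(X,\Omega^\bullet)$ be algebraic de Rham homology \cite{Ha2}. It vanishes unless $0\le i\le2\dim Z$, satisfies the K\"unneth formula, and is covariant for proper maps. Pushforward $\delta$ along the diagonal makes $H_0(Z)$ a coalgebra, whose counit is the trace $\tr:H_0(Z)\to k$. We extend $\tr$ by zero to the other degrees, and multiplicatively to tensor powers. If $Z$ is finite and $k$ is algebraically closed, the classes $[p]$ of the points form a basis of $H_0(Z)$, and $\delta[p]=[p]\otimes[p]$.

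The Koszul complex $\mathcal C=\omega_X\otimes(\Omega^\bullet,dW\wedge)[d]$ is acyclic off $Z$ and projects onto its first term $\omega_X[d]$. This gives
\begin{equation}\label{res}
\Res_Z\frac{\cdot}{dW}:\ \HH^0(X,\mathcal C)=\HH^0_Z(X,\mathcal C)\to H^d_Z(X,\omega_X)\to H_0(Z)\xrightarrow{\ \tr\ }k .
\end{equation}
We fix the sign so that a nondegenerate critical point contributes its Grothendieck residue. Over $\CC$, the image in $H^d_Z(X,\omega_X)$ of a section of $\omega_X^{\otimes 2}$ is, up to this sign, the coboundary of the class on $X\setminus Z$ integrated in \cite{CL}. So \eqref{res} is the virtual residue.

\subsection{Classical graph sums}
Let $F$ be algebraically closed of characteristic zero, and let $p$ be a nondegenerate critical point of a function $f$ over $F$. Choose formal coordinates with $f=f(p)+\frac12\sum y_i^2$. Formal $d$-forms modulo the image of $zd+df\wedge$ form a free $F[[z]]$-module with generator $dy=dy_1\cdots dy_d$. We write the class of a form $a$ as $a_p(z)\,dy$. The series $a_p$ is the stationary phase expansion of $a$. Another choice of $y$ changes the expansions at $p$ by a common sign.

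Consider a finite set $S$, invertible series $\zeta_p(z)$, and series $a_{i,p}(z)$, for $p\in S$. A \emph{kernel} is a matrix of series with
\begin{equation}\label{kernel}
D_{pq}(z,w)=D_{qp}(w,z),\qquad D_{pq}(z,-z)=\delta_{pq}.
\end{equation}
Write $\log(\zeta_p(z)/\zeta_p(0))=\sum_{j\ge1}l_{p,j}z^j$, and put
$$\Theta(\zeta_p)=\zeta_p(0)^{-\kappa_0}\exp\Bigl(-\sum_{j\ge1}l_{p,j}\kappa_j\Bigr),\qquad
E_{pq}=\frac{\delta_{pq}-D_{pq}}{z+w}.$$
For a stable graph $G$ with a colouring $v\mapsto p(v)\in S$ of its vertices, let
$$\mathrm{Cont}(G,p)=\frac1{|\Aut G|}\,\xi_{G*}\Bigl(\prod_v\Theta(\zeta_{p(v)})\prod_i a_{i,p(v_i)}(\psi_i)\prod_{e=vv'}E_{p(v)p(v')}(\psi_e,\psi_e')\Bigr),$$
where $v_i$ carries the $i$-th leg. Givental's graph sum is
\begin{equation}\label{graphsum}
\Phi^S_{g,n}(a)=\sum_{G,p}\mathrm{Cont}(G,p).
\end{equation}
Each term is unchanged when the signs of all expansions at one point are reversed. For a Morse function with $D=D_\sigma$ and $\zeta\in\sigma(H)$, this is the $R$-matrix action of \cite[Section 2]{PPZ}, with $R^{-1}$ the matrix of expansions of $\sigma$. We omit $S$ in the rest of this section.

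\begin{lemm}\label{glue}
If $G$ has one edge, then $\xi_G^*\Phi_{g,n}(a)=\Phi_G(a;D)$. The graph sum of the kernel $D-(z+w)P$ is $\sum_G|\Aut G|^{-1}\xi_{G*}\Phi_G(a;P)$.
\end{lemm}

\begin{proof}
By the excess intersection formula, the pullback has two kinds of terms. In the first, the node splits a vertex into two of the same colour. These carry the weight $\delta_{pq}$, since the $\kappa_j$ restrict additively. In the second, the node is already an edge, and its weight becomes $-(\psi+\psi')E_{pq}$. The sum of the two weights is $D_{pq}$.

For the second statement, the new edge weight is $E+P$. Expand the product over the edges and contract the edges marked $E$.
\end{proof}

To describe the forgetful map, define two operators on tuples of series:
$$(\Pi a)_p=\sum_{q\in S}a_q(0)D_{qp}(0,z),\qquad Ta=\frac{a-\Pi a}{z}.$$
Given a derivation $\partial$ of $F$ and elements $u_p\in F$, put
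\begin{equation}\label{nabla}
a_p^\nabla=z\partial a_p+u_pa_p,\qquad D^\nabla_{pq}=\frac{zw\,\partial D_{pq}+(wu_p+zu_q)D_{pq}}{z+w}.
\end{equation}
Both divisions are possible by \eqref{kernel}. Let $s_i$ be the sections of $\pi$. For a graph $G$ with one edge, let $\tilde\xi_G:\Mb_G\to\Mb_{g,n+1}$ be the lift of $\xi_G$ given by the node.

\begin{lemm}\label{forget}
With $G$ running over the graphs with one edge,
\begin{align}
\Phi_{g,n+1}(a,\zeta)-\pi^*\Phi_{g,n}(a)
&=\sum_is_{i*}\Phi_{g,n}(\dots,Ta_i,\dots)-\sum_G\frac{\tilde\xi_{G*}\Phi_G(a;T^{\otimes2}D)}{|\Aut G|},\label{string}\\
\pi_*\Phi_{g,n+1}(a,\zeta^\nabla)+\partial\Phi_{g,n}(a)
&=\sum_i\Phi_{g,n}(\dots,Ta_i^\nabla,\dots)-\sum_G\frac{\xi_{G*}\Phi_G(a;T^{\otimes2}D^\nabla)}{|\Aut G|}.\label{GM}
\end{align}
\end{lemm}

\begin{proof}
Suppose first that the last leg lies on a vertex of colour $p$ which is stable without it. Write $\Theta=\Theta(\zeta_p)$. From $\pi^*\kappa_j=\kappa_j-\psi_{n+1}^j$ we get $\Theta\,\zeta_p(\psi_{n+1})=\pi^*\Theta$. For a series $f$ in the classes $\psi_h$ of the other half-edges, put $f_h=(f-f|_{\psi_h=0})/\psi_h$. Then $f=\pi^*f+\sum_hs_{h*}f_h$. Hence
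\begin{align*}
\Theta\,\zeta_p(\psi_{n+1})f&=\pi^*(\Theta f)+\sum_hs_{h*}(\Theta f_h),\\
\pi_*\bigl(\Theta\,\zeta^\nabla_p(\psi_{n+1})f\bigr)&=-(\partial\Theta)f+u_p\sum_h\Theta f_h .
\end{align*}
In the remaining graphs the last leg lies on a rational trivalent vertex, of some colour $q$, inserted in a leg or an edge. This vertex and its last leg contribute $1$ in \eqref{string} and $u_q$ in \eqref{GM}.

Each left side is therefore a sum over graphs of type $(g,n)$ in which one leg or one edge has a modified weight. In \eqref{GM} the modified weight of a leg is
$$\partial a_p+u_p\frac{a_p(z)-a_p(0)}z+\sum_qu_qa_q(0)E_{qp}(0,z)=(Ta^\nabla)_p.$$
That of an edge is
\begin{multline*}
\partial E_{pp'}+u_p\frac{E_{pp'}(z,w)-E_{pp'}(0,w)}z+u_{p'}\frac{E_{pp'}(z,w)-E_{pp'}(z,0)}w\\
+\sum_qu_qE_{pq}(z,0)E_{qp'}(0,w)=\frac{\Xi_{pp'}-D^\nabla_{pp'}}{zw},
\end{multline*}
where $\Xi_{pp'}=\sum_qu_qD_{pq}(z,0)D_{qp'}(0,w)$. We have $D^\nabla_{pq}(z,0)=u_qD_{pq}(z,0)$, and symmetrically in the other variable. So each of $\Pi\otimes1$, $1\otimes\Pi$ and $\Pi\otimes\Pi$ sends $D^\nabla$ to $\Xi$. The edge weight is thus $-T^{\otimes2}D^\nabla$. The weights in \eqref{string} are the special case $\partial=0$, $u_p=1$.
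\end{proof}

The individual terms of \eqref{graphsum} have poles when two critical points collide. The next proposition, proved in the Appendix, says that the sum does not.

Let $\fo\supset\QQ$ be a complete discrete valuation ring with algebraically closed residue field. Take finitely many $f_j\in\fo[[x_1,\dots,x_d]]$ whose reductions have a critical point of type $A_1$ or $A_2$ at the origin. Assume that their critical points over the generic point are nondegenerate, and let $S$ be the disjoint union of these. We enlarge $\fo$ so that these points and their Morse coordinates are defined over $\Frac\fo$. Let $L_j$ be the module of $d$-forms over $\fo[[x]][[z]]$ modulo $zd+df_j\wedge$, and put $L=\bigoplus L_j$.

\begin{prop}\label{A2}
The module $L$ is free over $\fo[[z]]$, and $\sum_pa_p(z)b_p(-z)\in\fo[[z]]$ for $a,b\in L$. There is a kernel in $L\hot L$. If $D\in L\hot L$ is any kernel, $a_i\in L$, and $\zeta\in L$ is given by volume forms over $\fo$, then $\Phi^S_{g,n}(a)\in R^*(\Mb_{g,n})\otimes\fo$.
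\end{prop}

\section{Cohomology with supports and perturbations of $W$}

\subsection{Systems of perturbations}
Choose a finite affine cover $\{U_\alpha\}$ of $X$ and a finite family of regular functions on each $U_\alpha$. Give each function $f$ its own variable $t_f$. For nonempty sets of indices $I\subset J$, put $U_J=\bigcap_{\alpha\in J}U_\alpha$. Let $A_I=k[t_f]$, where $f$ runs through the families with $\alpha\in I$. On $U_J\times\Spec A_I$ we have the function
$$W_I=W+\sum t_ff,$$
with relative critical scheme $Z_{I,J}$. We often drop the indices.

\begin{defi}
The system is \emph{admissible} of level $N$ if the following hold.
\begin{enumerate}
\item The sets $U_\alpha^N$ cover $X^N$.
\item For all $I\subset J$, consider the parameters $t$ for which $W_I$ has on $U_J$ a degenerate critical point, a critical point not of type $A_1$ or $A_2$, or infinitely many critical points. These three sets have codimension at least $1$, $2$ and $(2d+1)N+2$ respectively.
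\end{enumerate}
\end{defi}

Condition (1) is that of a Weiss cover, as used for factorization algebras \cite{CG}. It can be met because every finite subset of a quasi-projective variety lies in an affine open set.

For (2), put $m=(2d+1)N+2$. Take families spanning the $3$-jets at every point and the $1$-jets at any $m$ distinct points, for instance all monomials up to a large degree in generators of $\mathcal O(U_\alpha)$. We call such families \emph{ample}. Among jets of critical points, the degenerate ones have codimension $1$ and those worse than $A_2$ have codimension $2$. The variety of parameters together with $m$ distinct critical points has dimension $\dim A_I$. Its fibre has dimension at least $m$ wherever the critical locus is infinite. This gives the three bounds.

We always take $N$ larger than the number of tensor factors in the formulas being considered. Lemma \ref{indep} will show that the choice does not matter.

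Order the pairs by $(I,J)\le(I',J')$ if $I'\subset I\subset J\subset J'$. A \emph{diagram} $M$ assigns to each pair a module over $\QQ[t]\subset A_I$. It has functorial transition maps, linear over the homomorphisms that set the superfluous variables to zero. Define
$$\Gamma(M)=H^*\bigl(\operatorname{holim}\,M\otimes^L_{\QQ[t]}\QQ\bigr).$$
Concretely, this is the cohomology of the cochains of the poset with values in the Koszul complexes of the $t_f$ on $M$. The definition extends to complexes of diagrams and respects quasi-isomorphisms. By cup product, a natural $\QQ[t]$-multilinear map $\varphi:M_1\times\dots\times M_r\to M$ induces a multilinear map $\Gamma(\varphi)$. This is compatible with composition and with permutation of the arguments.

The two basic complexes of diagrams are made of forms relative to $A_I$:
\begin{align*}
\cH&=\bigl(\Omega^\bullet(U_J\times\Spec A_I)[[z]],\ zd+dW_I\wedge\bigr)[d],\\
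\cK&=R\Gamma_{Z_{I,J}}(U_J\times\Spec A_I,\ \Omega^\bullet)[2d].
\end{align*}
Put $\bH=H^0(\cH)$ and $\bK=H^0(\cK)$. Locally, an element of $\bK$ is represented by a residue symbol whose denominators are powers of the partial derivatives of $W_I$.

A \emph{product} is a completed derived tensor product over $A$ of at most $N$ factors $\cH$ or $\cK$, each $\cH$ having its own formal variable. We also allow $\cH/z$ and $(\cH\hot\cH)/(z+w)$ as factors.

\subsection{An extension property}

\begin{lemm}\label{depth}
Let $A$ be a polynomial ring over $k$ in finitely many variables, and let $C$ be a bounded complex of $A$-modules. Suppose that the fibre $C\otimes^Lk(\fp)$ has cohomology in degrees $\ge-c$ for every prime $\fp$, and in degrees $\ge0$ if $\operatorname{ht}\fp\le c+1$. Then $H^i(C)=0$ for $i<0$, and the sequence
$$0\to H^0(C)\to H^0(C)\otimes\Frac A\to\bigoplus_{\operatorname{ht}\fp=1}H^1_\fp(C_\fp)$$
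is exact.
\end{lemm}

\begin{proof}
If $\fp$ has height $h$, the Koszul resolution gives $R\mathrm{Hom}(k(\fp),C_\fp)=C\otimes^Lk(\fp)[-h]$. A nonzero $\fp$-power torsion module has nonzero socle, so this complex and $R\Gamma_\fp(C_\fp)$ begin in the same degree. Hence $H^i_\fp(C_\fp)=0$ for $i<\min(h,2)$. Now use the spectral sequence of the filtration by codimension of support.
\end{proof}

Let $F$ be an algebraic closure of $\Frac A$. The critical points of $W_I$ over $F$ are finite in number and nondegenerate. An element of $\bH$ has an \emph{expansion} $(a_p)_p$ at these points. An element of $\bK$ has an expansion $\sum c_p[p]$ with $c_p\in F$. The same applies to products.

Let $\fp\subset A$ have height one. Choose a ring $\fo$ as in Proposition \ref{A2} dominating $A_\fp$, and let $x_1,\dots,x_r$ be the critical points in the closed fibre. The generic critical points specializing to $x_j$ form its \emph{cluster}. Other generic critical points may escape from $U_J$. Let $L=\bigoplus L_j$ be defined by the germs of $W_I$ at the $x_j$.

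Given an expansion, discard the escaping points and replace each symbol $[p]$ by the symbol $[x_j]$ of its cluster. We call the expansion \emph{integral at $\fp$} if the result lies in the corresponding product of $L$ and $\bigoplus\fo[x_j]$.

\begin{prop}\label{extend}
Every product $\cM$ has cohomology only in degree zero, where it is the corresponding product $\bM$ of $\bH$ and $\bK$. Moreover:
\begin{enumerate}
\item An element of $\bM$ is determined by its expansion.
\item A Galois invariant expansion comes from $\bM$ if and only if it is integral at every prime of height one.
\item $\Gamma(\bH)=H_+$, $\Gamma(\bK)=H_{-*}(Z)$, and $\Gamma(\bM)$ is the corresponding product of these.
\end{enumerate}
\end{prop}

\begin{proof}
We may work modulo powers of the formal variables and pass to the limit. Then $\cM$ is bounded and commutes with derived base change. It has no cohomology in positive degrees; for $\cK$ this holds because $U_J$ is affine and the critical scheme is locally given by $d$ equations. The fibres of $\cM$ lie in degrees $\ge-2dN$, and in degree zero wherever the critical locus is finite. Lemma \ref{depth} gives the first assertion and (1).

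By the same lemma, the obstructions in (2) lie in the groups $H^1_\fp(\cM_\fp)$. Their vanishing can be tested after the faithfully flat extension $A_\fp\to\fo$. Over $\fo$, the critical scheme is the disjoint union of finite local $\fo$-schemes through the $x_j$ and a scheme over $\Frac\fo$. The Grothendieck residues along the finite pieces kill exact forms and commute with base change \cite[III.9]{Ha1}. They give a map $\cK\otimes\fo\to\bigoplus\fo[x_j]$. Completion gives a map $\cH\otimes\fo\to L$.

Both maps are quasi-isomorphisms on the closed fibre, and so is any tensor product of them. A uniformizer therefore acts invertibly on the cone, and the map induces an isomorphism on local cohomology. On the generic fibre it discards the escaping points and replaces $[p]$ by $[x_j]$. This proves (2).

For (3), let the product have $\ell$ factors. Its fibre at $t=0$ depends only on $J$. It computes the cohomology over $U_J^\ell$ of the external product, on $X^\ell$, of the unperturbed complexes. For fixed $J$, the poset of pairs $(I,J')$ with $J'\subset J$ is contractible, because $(I,J')\le(I,J)\ge(J,J)$. So the homotopy limit can be taken over $J$ alone. It is the \v Cech complex of the cover $\{U_\alpha^\ell\}$ of $X^\ell$. The K\"unneth formula and the freeness of $H_+$ finish the proof.
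\end{proof}

The diagonal pushforward $\delta$, the product of polyvector fields, the maps in \eqref{res} before the trace, and the Gauss--Manin connection \cite{KO} are all defined functorially in families, on the level of complexes. They therefore induce maps between our modules, and $\Gamma$ of such a map is the usual map on $X$. By Proposition \ref{extend}, each of them is determined by its effect on expansions.

\subsection{The trace}
Let $S$ be any subset of the critical points over $F$. The \emph{total over $S$} of an element of $\bigoplus_{j\le N}\bK^{\otimes j}$ is the sum, in its expansion, of the coefficients of all $[p_1]\otimes\dots\otimes[p_j]$ with $p_1,\dots,p_j\in S$. The next lemma turns identities between graph sums into identities on $X$. Its proof uses a model for the homology of the Ran space of the critical locus.

\begin{lemm}\label{total}
Let $\varphi$ be a natural multilinear map with values in $\bigoplus_{j\le N}\bK^{\otimes j}$. If all totals of all values of $\varphi$ vanish, then $\tr\circ\,\Gamma(\varphi)=0$.
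\end{lemm}

\begin{proof}
Totals and traces are symmetric, so we may project to $\Sym^{\le N}\bK$. The map $x\mapsto\delta x-x$ from $\bK$ to $\Sym^{\le2}\bK$ defines a Koszul complex $\cR$ with
$$\cR^{-j}=\wedge^j\bK\otimes\Sym^{\le N-2j}\bK .$$
Its terms are sums of direct summands of products. So its derived fibres lie in degrees $\ge-(2d+1)N$.

At a geometric point with finite critical locus, the fibre is the part of degree $\le N$ of the Koszul complex of the polynomials $[p]^2-[p]$ in the variables $[p]$. Their leading terms form a regular sequence. Thus the fibre has cohomology only in degree zero, and this cohomology embeds in the ring of functions on the points with coordinates $0$ and $1$. The values at these points are the totals.

Lemma \ref{depth} now shows that $\cR$ is quasi-isomorphic to $H^0(\cR)$, and that $\varphi$ maps to zero in $H^0(\cR)$. Hence $\Gamma(\varphi)$ maps to zero in $\Gamma(\cR)$. All $\Gamma(\cR^{-j})$ lie in degrees $\le0$. So the degree zero part of $\Gamma(\cR)$ is the cokernel of
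$$H_0(Z)\otimes\Sym^{\le N-2}H_0(Z)\to\Sym^{\le N}H_0(Z),\qquad x\otimes y\mapsto(\delta x-x)y.$$
The trace factors through this cokernel because $\tr\circ\,\delta=\tr$.
\end{proof}

\subsection{Pairing and kernels}
By Propositions \ref{A2} and \ref{extend}, the expansions
$$\rho(a,b)=\sum_pa_p(z)b_p(-z)[p],\qquad\Delta_{pq}=\delta_{pq}$$
define a natural pairing $\rho:\bH\times\bH\to\bK[[z]]$ and a natural element $\Delta$ of $(\bH\hot\bH)/(z+w)$. We define the higher residue pairing by $\langle\,,\rangle=\tr\circ\,\Gamma(\rho)$.

\begin{lemm}\label{pairing}
The pairing $\langle\,,\rangle$ reduces to $\eta$ modulo $z$, and its inverse tensor is $\Gamma(\Delta)$. Splittings exist.
\end{lemm}

\begin{proof}
At a nondegenerate point the residue of $(a\cdot b)\zeta/dW_I$ is $a_p(0)b_p(0)$. This gives the first claim, so the pairing is perfect. Comparing expansions gives $(\rho\otimes\rho)(a\otimes\Delta\otimes b)=\delta\rho(a,b)$. Taking traces gives the second claim.

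The pairing is graded symmetric up to $z\mapsto-z$. Suppose that a section satisfies $\langle\sigma a,\sigma b\rangle\equiv\eta(a,b)+z^j\eta(Ba,b)$ modulo $z^{j+1}$. By the symmetry, $\sigma-\frac12z^j\sigma B$ is isometric modulo $z^{j+1}$. Induction on $j$ gives a splitting.
\end{proof}

Let $\bP$ be the diagram of pairs $(D,c)$, where $D\in\bH\hot\bH$ is symmetric, $c\in\QQ[t]$, and $D\equiv c\Delta$ modulo $z+w$. The pairs with $c=1$ are the kernels. They exist for each $(I,J)$, and they span $\bP$ over $\QQ[t]$. There is an exact sequence
$$0\to\bP\to(\bH\hot\bH)^{S_2}\oplus\QQ[t]\to\bigl((\bH\hot\bH)/(z+w)\bigr)^{S_2}\to0 .$$
By Proposition \ref{extend}(3), the last map is still onto after applying $\Gamma$. By Lemma \ref{pairing}, a splitting therefore determines a unique class $(D_\sigma,1)\in\Gamma(\bP)$, of degree zero.

A \emph{local operation} is a map $\varphi(m_1,\dots,m_r;D)$, with $D$ a kernel, obtained from a natural multilinear map on $M_1\times\dots\times M_r\times\bP^e$ by putting $(D,1)$ in the last $e$ places. Its \emph{global value} is obtained by applying $\Gamma$ and putting $(D_\sigma,1)$ in those places.

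The global value depends only on $\varphi$. Indeed, multiplying by $c$ raises $e$ without changing the value. For fixed $e$, polarization shows that $\varphi$ determines the symmetrization of the multilinear map, and only this matters because $(D_\sigma,1)$ is even. Global values respect sums, tensor products and compositions. Lemma \ref{total} holds for local operations, again by polarization.

\section{Residue form of the B-model}

Put $\chi=2g-2+n$, and put $\chi_v=2g_v-2+n_v$ for a vertex of a stable graph. The numbers $\chi_v$ are positive and their sum is $\chi$. For $a_i\in\bH$ and a kernel $D$, consider the expansion
\begin{equation}\label{local}
\Phi_{g,n}(a;D)=\sum_{G,p}\mathrm{Cont}(G,p)\otimes\prod_v[p(v)]^{\chi_v},
\end{equation}
where the colours are all the critical points over $F$. We regard a monomial as the average of its orderings. The total of \eqref{local} over $S$ is then $\Phi^S_{g,n}(a)$.

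\begin{prop}\label{regular}
Formula \eqref{local} defines a local operation with values in $R^*(\Mb_{g,n})\otimes\bK^{\otimes\chi}$.
\end{prop}

\begin{proof}
The expansion does not depend on the signs of the Morse coordinates, so it is Galois invariant. Let $\fp$ have height one. Discard the escaping points, and replace $[p]$ by a number $\lambda_j\in\QQ^\times$ when $p$ is in the $j$-th cluster. The result is the graph sum in which $\zeta$ is replaced by $\zeta/\lambda_j$ near $x_j$. It has coefficients in $\fo$ by Proposition \ref{A2}. Since this holds for all $\lambda_j$, the coefficient of each monomial in the $[x_j]$ is integral. By Proposition \ref{extend}, \eqref{local} lies in $R^*(\Mb_{g,n})\otimes\bK^{\otimes\chi}$.

The formula is a polynomial in $D$ of degree at most $3g-3+n$. Homogenize it by $c$ and polarize. On kernels, the polarization is a rational linear combination of values of \eqref{local}. So it takes values in the same module on all of $\bP$.

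It remains to check naturality. Since $\chi_v>0$, the coefficient of a monomial involves only the expansions at the points occurring in it. This gives compatibility with shrinking $U_J$.

Now set some variables to zero. The generic point of the smaller parameter space is a point of the larger one at which all critical points are nondegenerate. Over the strict henselization at that point, they extend to sections. The expansions and the residues along these sections are defined over this ring and commute with specialization. So the coefficient of each monomial specializes to the corresponding coefficient. The same argument shows that $\rho$ and $\Delta$ are natural.
\end{proof}

We define the correlator to be the trace of the global value:
\begin{equation}\label{definition}
\Omega^\sigma_{g,n}(a)=\tr\ \Gamma(\Phi_{g,n})(a;D_\sigma).
\end{equation}
The degree zero part of the class under the trace lies in
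$$R^*(\Mb_{g,n})\otimes\HH^{2d\chi}_{Z^\chi}(X^\chi,\Omega^\bullet).$$
The trace is the one that defines the virtual residue \eqref{res} on $X^\chi$.

\begin{lemm}\label{indep}
The pairing $\langle\,,\rangle$ and the classes $\Omega_{g,n}^\sigma$ do not depend on the admissible system.
\end{lemm}

\begin{proof}
Given two systems, first enlarge their families to ample ones, and then take the union of the covers. In the first step, set the new variables to zero. By the last paragraph of the previous proof this commutes with $\rho$, $\Delta$ and $\Phi$. In the second step, restrict to the subposet belonging to one cover. Both operations induce the identity on the groups in Proposition \ref{extend}(3).
\end{proof}

\begin{lemm}\label{T}
There is a local operation $\mathbf T:\bH\to\bK\hot\bH$, continuous and $A$-linear, whose total over $S$ in the factor $\bK$ is the operator $T$ of Section 2 at the points of $S$. After the trace on the first factor, its global value is
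$$a\longmapsto\bigl(a-\sigma(a\bmod z)\bigr)/z .$$
\end{lemm}

\begin{proof}
Pair $a$ with the first factor of $D$ by $\rho$, using a new variable $y$. This gives an element $\sum_j\Lambda_jy^j$ of $(\bK\hot\bH)[[y]]$, with expansion $\sum_qa_q(y)D_{qp}(-y,z)[q]$. Put $\mathbf Ta=\sum_{j\ge1}z^{j-1}\Lambda_j$. By \eqref{kernel} its expansion is
$$\sum_q\frac{\delta_{qp}a_p(z)-a_q(0)D_{qp}(0,z)}{z}\,[q],$$
which has the required totals. Globally, write $a=\sum z^j\sigma(b_j)$. Since $\sigma$ is isometric, the trace of $\Lambda_j$ is $\sigma(b_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Equivariance and the rule $z\mapsto\psi_i$ hold for \eqref{local}, so they hold for \eqref{definition}.

\emph{(1) and (4).} Replace each graph sum in Lemma \ref{glue} by \eqref{local}. In (4), treat $P\in(\bH\hot\bH)^{S_2}$ as a further input and polarize in it. The two sides are local operations with the same totals. Apply Lemma \ref{total}.

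\emph{(2).} We have $\Phi_{0,3}(a,b,c)=\sum_pa_p(0)b_p(0)c_p(0)\zeta_p(0)^{-1}[p]$. This is the expansion of the residue class of $(a\cdot b\cdot c)\zeta/dW_I$.

\emph{(3).} Apply Lemma \ref{total} to \eqref{string}, with $\mathbf T$ in place of $T$. We obtain the same identity for $\Omega$, with $T$ now the global operator of Lemma \ref{T}. This operator kills $\sigma(H)$. So the right side vanishes when $a_1,\dots,a_n\in\sigma(H)$, and this is the unit axiom of the field theory in (1), which is how (3) is to be read. For general $a_i\in H_+$ the right side is $\sum_is_{i*}\Omega_{g,n}(\dots,Ta_i,\dots)$, the usual correction for the pullback of $\psi$ classes.

\emph{(5).} Choose a system with $Z\subset U_0$, and restrict to the pair $I=J=\{0\}$. The classes $a_i$ and $D_\sigma$ lift to elements $\tilde a_i\in\bH$ and a kernel $\tilde D$. Then $\Omega_{g,n}(a)$ is the trace of $\Phi_{g,n}(\tilde a;\tilde D)$ at $t=0$.

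Over the henselization of $A$ at $0$, the part of the critical scheme through $Z$ is finite. The residue along it specializes to the trace. Generically it is the total over the set $S$ of critical points tending to $Z$. Thus $\Phi^S_{g,n}(\tilde a)$ is regular at $t=0$, with value $\Omega_{g,n}(a)$.

\emph{(6).} Extend $\partial$ to $A$ by $\partial t_f=0$, and then to $F$. The Gauss--Manin operators $z\nabla$ on $\bH$ and $\nabla$ on $\bK$ are natural and $\QQ[t]$-linear. Computing in Morse coordinates gives $\nabla[p]=0$ and $(z\nabla a)_p=a^\nabla_p$, as in \eqref{nabla} with $u_p=\partial(W_I(p))$.

The element $zw\nabla D$ has zero expansion modulo $z+w$. By Proposition \ref{extend} it is uniquely divisible by $z+w$, so $D\mapsto D^\nabla$ is a local operation. The trace is horizontal. Lemma \ref{total} therefore gives \eqref{GM} for $\Omega$.

For flat $\sigma$, Lemma \ref{T} gives $T(z\nabla\sigma b)=\sigma(\nabla^\sigma b)$. Also
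$$zw\nabla D_\sigma=w\alpha+z\beta+zw\gamma\qquad\text{with }\alpha,\beta,\gamma\in\sigma(H)^{\otimes2}.$$
Divisibility by $z+w$ forces $\alpha=\beta$ and $\gamma=0$. Hence $D_\sigma^\nabla=\alpha$, which is killed by $T^{\otimes2}$. The edge terms of \eqref{GM} vanish, and (6) follows.
\end{proof}

For $\lambda\in k^\times$, let $s_\lambda$ send a $j$-form $a(z)$ to $\lambda^{j-d}a(z/\lambda)$. This is an isomorphism from the twisted de Rham complex of $W$ to that of $\lambda W$. When $W=0$, call a splitting \emph{homogeneous} if it commutes with all $s_\lambda$. The induction in Lemma \ref{pairing}, started from a homogeneous section, produces one.

\begin{coro}\label{dimension}
Let $X$ be projective, $W=0$, and $\sigma$ homogeneous. Then $\Omega^\sigma$ is a cohomological field theory with unit. For $a_i\in H^{q_i}(X,\wedge^{p_i}T_X)$, the class $\Omega_{g,n}(\sigma a_1,\dots,\sigma a_n)$ has pure codimension $d(g-1)+\sum p_i$. It vanishes unless $\sum p_i=\sum q_i$.
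\end{coro}

\begin{proof}
Compare the systems $W_I$ and $\lambda W_I$, which have the same $\bK$. We have $(s_\lambda a)_p(z)=\lambda^{-d/2}a_p(z/\lambda)$, so $\lambda^ds_\lambda^{\otimes2}$ takes kernels to kernels. Under these substitutions the codimension $r$ part of \eqref{local} is multiplied by $\lambda^{d(g-1)-r}$.

Globally, $D_\sigma$ is fixed and $\sigma a_i$ is multiplied by $\lambda^{-p_i}$. This gives the codimension. The trace vanishes unless the total degree $\sum(q_i-p_i)$ is zero. Finally $\zeta\in\sigma(H)$, because $\zeta$ is invariant and $zH_+$ has no nonzero invariant element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LGCY}]
Choose a Weiss cover $\{U_\alpha\}$ of $Y$, and families of functions on the $U_\alpha$ which restrict to ample families on $Q$. Pull them back to $X$. Write $f=\sum t_ff$ for the perturbation. By Lagrange multipliers, projection identifies the critical scheme of $W+f$ with that of $f|_Q$.

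Near a critical point choose coordinates $(x,q)$ on $Y$ with $s=(q_1,\dots,q_c)$, and let $p_i$ be the fibre coordinates. Write $f=f(x,0)+\sum q_if_i(x,q)$, and put $p_i'=p_i+f_i$. Then
$$W+f=f(x,0)+\sum p_i'q_i .$$
So the singularity types agree, and both systems are admissible. Applying $zd+d(W+f)\wedge$ shows that $q_ih(x,q)\,dx\,dq\,dp'$ has zero class. The Hessian of $\sum p_i'q_i$ is $(-1)^c$. Hence $\epsilon\,h(x,q)\,dx\,dq\,dp$ and $h(x,0)\,dx$ have the same expansion, for a suitable choice of sign.

The module $(H^0(U_J,\omega_Y\otimes\det V)\otimes A)[[z]]$ maps to $\bH_Q$ by restriction, and to $\bH_X$ by $\epsilon$ times pullback. Both maps are onto, as one sees modulo $z$. By the previous paragraph and Proposition \ref{extend}(1) they have the same kernel. This gives a natural isomorphism $\bH_Q\cong\bH_X$ which preserves expansions and sends $\zeta_Q$ to $\epsilon\zeta_X$.

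By Proposition \ref{extend}(2), $\bK_Q$ and $\bK_X$ consist of the same expansions. These identifications preserve $\delta$, $\rho$, $\Delta$ and $\Phi_{g,n}$. They preserve the trace too, since a coalgebra has only one counit. Now apply $\Gamma$.
\end{proof}

\section{Appendix: graph sums near an $A_2$ point}

We prove Proposition \ref{A2}. The idea is that of \cite{Mi,Ja1}. We give the details because we need arbitrary volume forms and kernels. Put
$$B_0(z)=\sum_{m\ge0}\frac{(6m)!}{(2m)!(3m)!}(-z)^m,\qquad
B_1(z)=\sum_{m\ge0}\frac{1+6m}{1-6m}\,\frac{(6m)!}{(2m)!(3m)!}(-z)^m .$$
These series satisfy \cite{PPZ}
\begin{equation}\label{B}
B_0(z)B_1(-z)+B_0(-z)B_1(z)=2.
\end{equation}

We recall Pixton's relations. Fix $b\in\{0,1\}^n$, and give each vertex of a stable graph $G$ a variable $\varepsilon_v$ with $\varepsilon_v^2=1$. Put $\Theta(B_0(\varepsilon_vz))$ at each vertex and $\varepsilon^{b_i}B_{b_i}(\varepsilon\psi_i)$ at the $i$-th leg. At each edge put
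$$\frac{\varepsilon+\varepsilon'-\varepsilon'B_0(\varepsilon\psi)B_1(\varepsilon'\psi')-\varepsilon B_1(\varepsilon\psi)B_0(\varepsilon'\psi')}{\psi+\psi'} .$$
Here $\varepsilon,\varepsilon'$ are the variables of the adjacent vertices. Take the coefficient of $\prod\varepsilon_v^{g_v-1}$, push forward by $\xi_G$, and sum over $G$ with weight $2^{-h^1(G)}/|\Aut G|$. Let $\mathcal P^r_{g,b}$ be the part of codimension $r$.

\begin{theo}[\cite{PPZ} in cohomology; {\cite[Theorem 1]{Ja2}} in Chow]\label{Pixton}
If $3r>g-1+\sum b_i$, then $\mathcal P^r_{g,b}=0$ in $R^r(\Mb_{g,n})$.
\end{theo}

\begin{proof}[Proof of Proposition \ref{A2}]
For a germ of type $A_1$, Morse coordinates exist over $\fo$. Then $L_j=\fo[[z]]\,dy$, the tensor $D_j=dy\otimes dy$ is a kernel, and every term of its graph sum is integral.

A germ of type $A_2$ can be written over $\fo$ as a constant plus
$$x^3/3-tx+\tfrac12\sum y_i^2,$$
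with $t\ne0$ in the maximal ideal. We suppress the variables $y_i$. The Jacobian ring is $\fo[x]/(x^2-t)$, so $L_j$ is free with basis $dx,\ x\,dx$. The critical points are $x_p=\pm\sqrt t\in\fo$.

Put $x=x_p+u$. The expansions are obtained from $\exp(u^3/3z)$ and $(x_p+u)\exp(u^3/3z)$ by replacing $u^{2m}$ with $(2m-1)!!\,(-z/2x_p)^m$, dropping odd powers, and dividing by $\sqrt{2x_p}$. This gives
$$(dx)_p=\frac1{\sqrt{2x_p}}B_0\Bigl(\frac z{576x_p^3}\Bigr),\qquad
(x\,dx)_p=\frac{x_p}{\sqrt{2x_p}}B_1\Bigl(\frac z{576x_p^3}\Bigr).$$
By \eqref{B}, the pairing has matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in this basis. So $D_j=dx\otimes x\,dx+x\,dx\otimes dx$ is a kernel. This proves all but the last assertion, which we prove in three steps.

\emph{Step 1: one germ, $D=D_j$ and $\zeta=dx$.} Substitute the expansions into \eqref{graphsum}, with $x_{p(v)}=\varepsilon_v\sqrt t$. The square roots give the factor $(2x_{p(v)})^{g_v-1}$ at each vertex, and $2x_p\delta_{pq}=x_p+x_q$. The codimension $r$ part of $\Phi_{g,n}(x^{b_1}dx,\dots,x^{b_n}dx)$ is therefore
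$$2^g\,576^{-r}\,(\sqrt t\,)^{\,g-1+\sum b_i-3r}\ \mathcal P^r_{g,b}.$$
It is integral by Theorem \ref{Pixton}. Arbitrary inputs follow by linearity over $\fo[[z]]$.

\emph{Step 2: one germ, $D=D_j$ and any $\zeta$.} Modulo $z$ we have $\zeta=(\alpha+\beta x)dx$ with $\alpha$ a unit. The graph sum is homogeneous in $\zeta$, so we may take $\alpha=1$. Then $h_p=\zeta_p/(dx)_p$ has constant term $1+\beta x_p$, which is $1$ modulo the maximal ideal.

Let $\pi_m$ forget $m$ points. We use the standard identity
$$\sum_{m\ge0}\frac1{m!}\,\pi_{m*}\prod_{i=n+1}^{n+m}\psi_i\bigl(1-h_p(\psi_i)\bigr)=\Theta(h_p).$$
It converges over $\Frac\fo$. Indeed, the number of factors divisible by $\psi_i^2$ is bounded by the dimension, and the other factors sum to a binomial series in $1-h_p(0)$.

Put $\tau=z(dx-\zeta)\in L_j$. We claim that
$$\Phi^{\zeta}_{g,n}(a)=\sum_{m\ge0}\frac1{m!}\,\pi_{m*}\Phi^{dx}_{g,n+m}(a,\tau,\dots,\tau),$$
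where the superscript indicates the volume form. Since $z$ divides $\tau$, a vertex which is unstable without the new legs contributes zero for dimension reasons. At any other vertex, the factors $\psi_i$ of the new legs allow us to replace the other $\psi$ classes by their pullbacks. They also allow us to replace $\Theta((dx)_p)\prod_i(dx)_p(\psi_i)$ by the pullback of $\Theta((dx)_p)$. The identity above then turns the vertex class into $\Theta((dx)_p)\Theta(h_p)=\Theta(\zeta_p)$. This proves the claim. Every term on the right is integral by Step 1, so the sum is integral.

\emph{Step 3: the general case.} The expansions embed $(L\hot L)/(z+w)$ in the space of matrices of series. So any kernel has the form $D=\sum_jD_j-(z+w)P$ with $P\in L\hot L$. The graph sum of $\sum_jD_j$ is the sum of those of the separate germs, and is integral by the previous steps. The second formula of Lemma \ref{glue} shows that the graph sum of $D$ is integral.
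\end{proof}

\begin{thebibliography}{99}

\bibitem{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa. Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes. Comm. Math. Phys. {\bf 165} (1994).

\bibitem{CT} A. C\u ald\u araru, J. Tu. Effective categorical enumerative invariants. Preprint (2024).

\bibitem{CL} H.-L. Chang, M.-L. Li. Virtual residue and an integral formalism. arXiv:1508.02769.

\bibitem{Co} K. Costello. The partition function of a topological field theory. J. Topol. {\bf 2} (2009).

\bibitem{CG} K. Costello, O. Gwilliam. Factorization algebras in quantum field theory, Vol. 1. Cambridge University Press (2017).

\bibitem{CoL} K. Costello, S. Li. Quantum BCOV theory on Calabi--Yau manifolds and the higher genus B-model. arXiv:1201.4501.

\bibitem{De} Y. Deshmukh. A homotopical description of Deligne--Mumford compactifications. Preprint (2022).

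\bibitem{Gi} A. Givental. Semisimple Frobenius structures at higher genus. Int. Math. Res. Not. (2001).

\bibitem{Ha1} R. Hartshorne. Residues and duality. Lecture Notes in Math. {\bf 20} (1966).

\bibitem{Ha2} R. Hartshorne. On the de Rham cohomology of algebraic varieties. Publ. Math. IH\'ES {\bf 45} (1975).

\bibitem{Ja1} F. Janda. Frobenius manifolds near the discriminant and relations in the tautological ring. arXiv:1505.03419.

\bibitem{Ja2} F. Janda. Relations on $\Mb_{g,n}$ via equivariant Gromov--Witten theory of $\PP^1$. Algebr. Geom. {\bf 4} (2017). arXiv:1509.08421.

\bibitem{KO} N. Katz, T. Oda. On the differentiation of de Rham cohomology classes with respect to parameters. J. Math. Kyoto Univ. {\bf 8} (1968).

\bibitem{LW} S. Li, H. Wen. On the $L^2$-Hodge theory of Landau--Ginzburg models. arXiv:1903.02713.

\bibitem{Mi} T. Milanov. Analyticity of the total ancestor potential in singularity theory. Adv. Math. {\bf 255} (2014). arXiv:1303.3103.

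\bibitem{Mo} T. Mochizuki. A generalization of Barannikov--Kontsevich theorem. arXiv:2508.18690.

\bibitem{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine. Relations on $\Mb_{g,n}$ via 3-spin structures. J. Amer. Math. Soc. {\bf 28} (2015). arXiv:1303.1043.

\bibitem{Sa} C. Sabbah. Duality for Landau--Ginzburg models. arXiv:2212.07745.

\bibitem{ST} Y. Shen, J. Tu. B-model categorical enumerative invariants and holomorphic anomaly equations. arXiv:2606.07960.

\bibitem{Tu} J. Tu. Geometry from B-model categorical enumerative invariants. arXiv:2612.31896.

\bibitem{Va} C. Vafa. Topological Landau--Ginzburg models. Mod. Phys. Lett. A {\bf 6} (1991).

\end{thebibliography}

\end{document}
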